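\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[all]{xy}

\title{Gromov--Witten invariants of symplectic quotients\\
       and vortices of Chern number zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\rm G}}
\newcommand{\EG}{{\rm EG}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Jj}{{\mathcal J}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\om}{{\omega}}
\newcommand{\p}{{\partial}}
\renewcommand{\phi}{{\varphi}}
\newcommand{\GW}{{\rm GW}}
\newcommand{\QH}{{\rm QH}}
\newcommand{\CF}{{\rm CF}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\av}{{\rm av}}
\newcommand{\im}{{\rm im}\,}
\newcommand{\sign}{{\rm sign}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step~#1.} {\it #2}\par\smallskip\noindent}

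\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\maketitle

\begin{abstract}
We compare the symplectic vortex invariants of a Hamiltonian group action
with the Gromov--Witten invariants of the symplectic quotient. The ambient
manifold is aspherical and convex at infinity, and we assume that vortices
over the plane and holomorphic spheres in the quotient have nonnegative
Chern number. We prove that, in every genus and for cohomology classes of
every degree, the two invariants are related by a ring homomorphism from
equivariant to quantum cohomology. The relation involves a change of the
Novikov variables and a normalizing factor, both with integer coefficients.
This removes the restrictions on genus and degree from a theorem of Gaio
and Salamon and extends it beyond the monotone case. The proof does not use
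virtual techniques.
\end{abstract}


\section{Introduction}\label{sec:intro}

Let $\bar M$ be the symplectic quotient of a Hamiltonian $\G$-manifold $M$.
Under a nonnegativity condition on the first Chern class we construct a
ring homomorphism $\phi$ for which the triangle
$$
\xymatrix{
H^*_\G(M)\ar[rr]^\phi\ar[dr]_{\Phi_\Sigma} & &
\QH^*_\rho(\bar M)\ar[dl]^{\lambda^{1-g}\GW^\rho_\Sigma}\\
& \Lambda &}
$$
commutes for every closed Riemann surface $\Sigma$. Here $g$ is the genus,
$\Lambda$ is a Novikov ring, $\lambda$ is a unit in $\Lambda$, and
$\Phi_\Sigma$ is the generating series of the vortex invariants
of~\cite{CGS,CGMS,Mu}. The series $\GW^\rho_\Sigma$ collects the
Gromov--Witten invariants of $\bar M$, in variables that have been changed
by a mirror map $\rho$. Gaio and Salamon~\cite{GS} obtained such a triangle
for $\Sigma=S^2$ in the monotone case, provided that $H^*_\G(M)$ is
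generated in degrees below twice the minimal Chern number. That a relation
of this kind holds in general is a conjecture of Salamon (see~\cite{Zi}).
Our results are Theorem~A and Corollary~A'. We first recall the setting.

\subsection*{Invariants of Hamiltonian group actions}

Let $\G$ be a compact connected Lie group with an invariant inner product
on its Lie algebra $\g$. Let $(M,\om)$ be a connected symplectic manifold
on which $\G$ acts with moment map $\mu:M\to\g$ and infinitesimal action
$L_x:\g\to T_xM$. We make the following standing assumptions.
\begin{description}
\item[(H1)] {\it The map $\mu$ is proper, and $\mu^{-1}(0)$ is a nonempty
set on which $\G$ acts freely.}
\item[(H2)] {\it The form $\om$ vanishes on $\pi_2(M)$. There are an
invariant compatible almost complex structure $J_0$ and a proper invariant
function $f:M\to[0,\infty)$ such that, for $x$ outside a compact set and
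$\xi\in T_xM$,}
$$
\langle\nabla_\xi\nabla f,\xi\rangle
+\langle\nabla_{J_0\xi}\nabla f,J_0\xi\rangle\ge0,\qquad
df(x)J_0L_x\mu(x)\ge0.
$$
\end{description}
The convexity condition is that of~\cite{CGMS}. It follows from the one
in~\cite{GS}. The quotient $\bar M:=\mu^{-1}(0)/\G$ is closed and connected.
We write $H^*(\bar M)$ for its integral cohomology modulo torsion, and
$\kappa$ for both natural maps $H^*_\G(M;\Z)\to H^*(\bar M)$ and
$H_2(\bar M;\Z)\to H_2^\G(M;\Z)$. The first is onto over $\Q$~\cite{Ki}.
For $B\in H_2^\G(M;\Z)$ we abbreviate
$$
\om(B):=\langle[\om-\mu],B\rangle,\qquad
c_1(B):=\langle c_1^\G(TM),B\rangle.
$$

The vortex equations for a connection $A$ on a principal $\G$-bundle
$P\to\Sigma$ and an equivariant map $u:P\to M$ are
\begin{equation}\label{eq:vortex}
\bar\p_{J,A}(u)=0,\qquad *F_A+\mu(u)=0.
\end{equation}
Suppose that $\Sigma$ is closed and has large area. After a generic
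Hamiltonian perturbation, the gauge equivalence classes of solutions in the
class $B$ form a closed oriented manifold of dimension
$(1-g)\dim\bar M+2c_1(B)$. It has an evaluation map to $M\times_\G\EG$, and
$\Phi_{B,\Sigma}(\alpha)\in\Z$ is the integral of the pullback of
$\alpha\in H^*_\G(M;\Z)$. This number does not depend on the metric on
$\Sigma$, on $J$, or on the perturbation~\cite{CGMS}.

Let $J$ be an invariant compatible almost complex structure, equal to $J_0$
outside a compact set, and let $\bar J$ be the induced structure on
$\bar M$. A {\bf $J$-bubble} is either a nonconstant $\bar J$-holomorphic
sphere in $\bar M$, or a solution of~(\ref{eq:vortex}) over $\C$ with
precompact image and finite positive energy. A bubble has a class
$B\in H_2^\G(M;\Z)$, and its energy is $\om(B)$
\cite[Section~11]{GS}. The monotonicity hypothesis (H3) of~\cite{GS} says
that $\om$ is a positive multiple of $c_1$ on spherical classes. We replace
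it by a weaker condition.
\begin{description}
\item[(H3')] {\it Every $J_0$-bubble has Chern number $c_1(B)\ge0$.}
\end{description}
Under (H3') the Gromov--Witten invariants $\GW_{\bar B,\Sigma}$ of $\bar M$,
with fixed complex structure and fixed marked points, are defined as
in~\cite{RT,MS}. One counts curves for a generic $z$-dependent almost
complex structure near $\bar J_0$ and a small generic Hamiltonian
perturbation (see Corollary~\ref{cor:JE}).

\subsection*{The main theorem}

Let $\Lambda$ be the ring of series $\sum n_Bq^B$, with $n_B\in\Z$ and
$\om(B)\ge0$, that have finitely many terms below each value of $\om$. Put
$\deg q^B:=2c_1(B)$. Let $\Gamma\subset H_2^\G(M;\Z)$ be the monoid generated
by the classes of the $J_0$-bubbles, let $R\subset\Lambda$ be the ring of
series supported in $\Gamma$, and let $R_+\subset R$ be the ideal of series
without constant term. Given a homomorphism $\rho$ from $H_2(\bar M;\Z)$ to
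the multiplicative group $1+R_+$, define
$$
Q^{\bar B}:=\rho(\bar B)\,q^{\kappa(\bar B)},\qquad
\GW^\rho_\Sigma:=\sum_{\bar B}\GW_{\bar B,\Sigma}\,Q^{\bar B},\qquad
\Phi_\Sigma:=\sum_B\Phi_{B,\Sigma}\,q^B.
$$
We extend $\GW^\rho_\Sigma$ multilinearly over $R$.

\medskip
\noindent{\bf Theorem~A.}
{\it Assume {\rm(H1)}, {\rm(H2)}, and {\rm(H3')}. Then there are a series
$\lambda\in1+R_+$ and a homomorphism $\rho:H_2(\bar M;\Z)\to1+R_+$, both
involving only classes of Chern number zero, and a degree preserving
additive map
$$
\phi:H^*_\G(M;\Z)\to H^*(\bar M)\otimes R,\qquad
\phi=\kappa\ \ {\rm modulo}\ R_+,
$$
with the following property. For every closed connected Riemann surface
$\Sigma$ of genus $g\ge0$, every $k\ge1$, and all
$\alpha_1,\dots,\alpha_k\in H^*_\G(M;\Z)$,}
\begin{equation}\label{eq:A}
\Phi_\Sigma(\alpha_1\smile\cdots\smile\alpha_k)
=\lambda^{1-g}\,\GW^\rho_\Sigma(\phi(\alpha_1),\dots,\phi(\alpha_k)).
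\end{equation}

\medskip
\noindent{\bf Remarks.}
{\bf(i)} Suppose that every $J_0$-bubble has Chern number at least $N\ge1$.
Then, for reasons of degree, $\lambda=1$, $\rho=1$, and
$\phi(\alpha)=\kappa(\alpha)$ for $\deg\alpha<2N$. The main theorem
of~\cite{GS} is the resulting identity in the case where $M$ is monotone,
$g=0$, and all $\alpha_i$ have degree less than $2N$. Gaio and Salamon also
indicate an extension to higher genus, for classes of these degrees.

\smallskip
\noindent{\bf(ii)} Ziltener~\cite{Zi} developed the bubbling and Fredholm
theory of vortices over $\C$, with the aim of defining $\phi$ by counting
them. Xu~\cite{X2} completed this construction for contractible monotone
$M$ and proved that it gives a ring homomorphism. His theorems do not
concern the invariants $\Phi$. Neither do those of Pomerleano and
Teleman~\cite{PT}, who study compact monotone manifolds by Floer theory.
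For K\"ahler targets Tian and Xu~\cite{TX} define a correction class by
virtual methods and conjecture a comparison formula. In algebraic geometry
much more is known. Woodward~\cite{Wo} proved the genus zero relation
without a positivity assumption. The shape of~(\ref{eq:A}), including the
factor that depends on the genus, is familiar from quasimap
wall-crossing~\cite{CK,Zh}. Theorem~A needs no integrable complex structure.

\smallskip
\noindent{\bf(iii)} The presentation of the second Hirzebruch surface as a
quotient of $\C^4$ satisfies (H3') but not (H3). In Appendix~\ref{app:F2}
we show that the identity of~\cite{GS} fails in this example, and that
Theorem~A cannot hold there with $\rho=1$.

\smallskip
\noindent{\bf(iv)} The full conjecture~\cite{Zi,X2} allows holomorphic
spheres in $M$ and bubbles of negative Chern number. We do not prove it in
that generality. Our map $\phi$ counts vortices on a disc with a
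cylindrical end, and we do not compare it with the count over $\C$. We know
no example with $\lambda\ne1$.

\subsection*{Equivariant and quantum cohomology}

Let $\QH^*_\rho(\bar M)$ be the module $H^*(\bar M)\otimes R$ with the
product defined by
$$
\int_{\bar M}(a*b)\smile c:=\GW^\rho_{S^2}(a,b,c).
$$
This is the small quantum cohomology ring in the variables $Q^{\bar B}$. By
the divisor axiom it is also the quantum cohomology with bulk class
$\log\rho\in H^2(\bar M)\otimes R_\Q$, where $R_\Q$ is defined like $R$ with
rational coefficients. A homomorphism into a ring deformed by a bulk class
is what the general conjecture predicts~\cite[Section~1.4]{X2}.

\medskip
\noindent{\bf Corollary~A'.}
{\it The map $\phi:H^*_\G(M;\Z)\to\QH^*_\rho(\bar M)$ is a unital ring
homomorphism, and its image spans $H^*(\bar M)\otimes R_\Q$.}

\begin{proof}
Choose classes $\beta_j$ such that the $\kappa(\beta_j)$ form a basis of
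$H^*(\bar M;\Q)$. Since $\phi=\kappa$ modulo $R_+$, the $\phi(\beta_j)$ form
a basis over $R_\Q$. Two-point invariants of $S^2$ with fixed marked points
vanish for $\bar B\ne0$, so $\GW^\rho_{S^2}(a,b)=\int a\smile b$.
Apply~(\ref{eq:A}) to $\alpha\smile\alpha'\smile\beta_j$, once with $k=2$
and once with $k=3$. This gives
$$
\int_{\bar M}\phi(\alpha\smile\alpha')\smile\phi(\beta_j)
=\int_{\bar M}(\phi(\alpha)*\phi(\alpha'))\smile\phi(\beta_j)
$$
for every $j$, so $\phi$ is multiplicative. In particular $\phi(1)$ acts as
the identity on a basis.
\end{proof}

\subsection*{Outline of the proof of Theorem~A}

Following~\cite{GS}, we multiply the area form by $\eps^{-2}$ and let $\eps$
tend to zero. Vortices then converge to holomorphic curves in $\bar M$ with
bubbles attached. In~\cite{GS} the bubbles are excluded by a dimension
count. In our situation they occur at the marked points and, with Chern
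number zero, at arbitrary points of $\Sigma$. We do not make their moduli
spaces regular and we do not glue them.

Instead we count together all vortices that converge to a given curve
$\bar u$. Theorem~B shows that the resulting multiplicity $m(\bar u)$ is
defined for smooth maps and is a homotopy invariant. Theorem~C describes
how vortex counts behave under surgery along a long neck, for fixed $\eps$.
It implies that $\lambda^{g-1}m(\bar u)$ is a bordism invariant, and hence a
character $\rho$ of $H_2(\bar M;\Z)$. This is Theorem~D. Finally, surgery
around the $i$th marked point replaces the class $\alpha_i$ by a Floer
cocycle of $\bar M$, which represents $\phi(\alpha_i)$.

Theorem~C is proved by exchanging the halves of two necks. The rotation
that compares the linearized operators is taken from Bauer's gluing
theorem~\cite{Ba}. Bubbles of Chern number zero may sit anywhere on the
necks, so we make the exchange at the first place where both necks are free
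of them. This is modelled on the tail switching argument for lattice
paths~\cite{GV}. Vortices on surfaces with cylindrical ends were studied
earlier in~\cite{CW,X1}, among others.

Section~\ref{sec:vortex} contains the compactness results, and
Section~\ref{sec:hol} the facts about curves in $\bar M$. Theorems~B, C,
and~D are stated in Section~\ref{sec:adiabatic} and proved in the sections
that follow. Numbered references to~\cite{GS} are to the preprint version
of June 2001.


\section{Vortices}\label{sec:vortex}

Fix a neighbourhood $U=\{|\mu|<\delta_0\}$ of $\mu^{-1}(0)$ on whose closure
$\G$ acts freely. We take it so small that
\begin{equation}\label{eq:inj}
\im L_x\cap\im JL_x=0
\end{equation}
for $x\in U$ and $J$ near $J_0$. The {\bf data} on an oriented surface are a
complex structure, an area form $\sigma$, a family $J=(J_z)$ of invariant
compatible almost complex structures, and a $1$-form $H$ with values in the
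invariant functions on $M$. We require $J_z=J_0$ and $H=0$ outside $U$. For
$\eps>0$ an {\bf $\eps$-solution} is a solution of
\begin{equation}\label{eq:eps}
(d_{H,A}u)^{0,1}=0,\qquad F_A+\eps^{-2}\mu(u)\,\sigma=0,
\end{equation}
where $d_{H,A}u:=d_Au+X_H(u)$. We write $\hat u$ for the induced map to
$M/\G$. A {\bf $0$-solution} is a map to $\bar M$ that solves the induced
perturbed Cauchy--Riemann equation. Put
$$
e:=|d_{H,A}u|+\eps^{-1}|\mu(u)|,\qquad
\Ee:=\int\Bigl(\tfrac12|d_{H,A}u|^2+\eps^{-2}|\mu(u)|^2\Bigr)\sigma,
$$
omitting the terms with $\mu$ when $\eps=0$. On a closed surface the energy
$\Ee$ equals $\om(B)$ plus the integral along $u$ of the curvature of $H$.
If the energy is bounded and $\eps$ is small, then any given open subset of
the surface contains points that are mapped close to $\mu^{-1}(0)$. In that
case the gauge group acts freely, and the maximum principle confines $u$ to
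a fixed compact subset of $M$ \cite[Section~2]{CGMS}. This set also contains
all bubbles, and a vortex bubble has a limit in $\bar M$ at infinity
\cite[Proposition~11.1]{GS}. On noncompact surfaces we consider only
solutions with values in this compact set.

\begin{lemma}[\cite{GS,CGMS,Zi}]\label{le:compact}
Let $(u_\nu,A_\nu)$ be $\eps_\nu$-solutions of bounded energy on open sets
that exhaust a surface $\Omega$. Assume that $\eps_\nu\to\eps\in[0,\infty)$,
that the data converge in $C^\infty_{\rm loc}$, and that the limits $J_z$
range in a compact set. Then there is a constant $\hbar>0$, depending only
on this compact set, such that every $J_z$-bubble has energy at least
$\hbar$. After passing to a subsequence, there are an $\eps$-solution on
$\Omega$ and a finite set $Z\subset\Omega$ with the following properties.
\begin{description}
\item[(i)] On compact subsets of $\Omega\setminus Z$ the functions $e_\nu$
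are bounded, the maps $\hat u_\nu$ converge uniformly to the limit solution,
and the energies converge.
\item[(ii)] On every neighbourhood of a point of $Z$ we have
$\sup e_\nu\to\infty$ and $\liminf\Ee(u_\nu,A_\nu)\ge\hbar$.
\item[(iii)] If $\eps>0$, then $Z=\emptyset$ and the convergence is in
$C^\infty_{\rm loc}$ up to gauge.
\end{description}
\end{lemma}

For $\eps>0$ this is the compactness theorem of~\cite[Section~3]{CGMS}. For
$\eps=0$ it is Step~5 in the proof of Theorem~A in~\cite[Section~12]{GS};
see also~\cite[Chapter~2]{Zi}. The Hamiltonian term is absorbed by the graph
construction~\cite[Appendix~A]{GS}. In that argument monotonicity serves
only to provide $\hbar$, and it is not needed for this purpose. Indeed, by
the mean value inequality a vortex over $\C$ of small energy stays in $U$.
It projects to a sphere of small area in $\bar M$, so its real homology
class, and with it its energy, is zero.

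Fix $r_0>0$ such that the balls of radius $3r_0$ about points of $\bar M$
are convex subsets of $U/\G$. A circle in the domain is called {\bf small}
if $\hat u$ maps it into a ball of radius $r_0$ about a point of $\bar M$.
Along a small circle the bundle $P$ is the pullback of $U\to U/\G$, so it
can be capped off by a disc in that ball. Thus a compact surface with small
boundary circles has a class in $H_2^\G(M;\Z)$. This class is additive under
cutting along small circles. It vanishes for a cylinder all of whose
circles are small.

\begin{lemma}\label{le:class}
Let $z\in Z$ in Lemma~\ref{le:compact}. For small $r$ and along a
subsequence, the class of $u_\nu$ on the disc $B_r(z)$ is constant and is a
sum of classes of $J_z$-bubbles.
\end{lemma}

\begin{proof}
We may assume that $m:=\lim_{r\to0}\lim_\nu\Ee(u_\nu,A_\nu;B_r(z))$ exists.
We use induction on the integer part of $2m/\hbar$. Let $z_\nu\to z$ be
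points at which $e_\nu$ attains its maximum near $z$. Choose
$\delta_\nu\to0$ such that $B_{\delta_\nu}(z_\nu)$ carries the energy
$m-\hbar/2$, and rescale about $z_\nu$ by
$r_\nu:=\max\{\delta_\nu,\eps_\nu\}$. This replaces $\eps_\nu$ by
$\eps_\nu/r_\nu\le1$, and the rescaled data converge to constant data with
$H=0$. By Lemma~\ref{le:compact} a subsequence converges, away from a finite
set $Z'$, to a solution $w$ that is constant or, up to dilation, a
$J_z$-bubble.

For a large constant $c$ and large $\nu$, all circles about $z_\nu$ with
radius between $cr_\nu$ and $1/c$ are small. Otherwise we could rescale by
radii $s_\nu\to0$ with $s_\nu/r_\nu\to\infty$ and obtain either a point of
concentration or a nonconstant holomorphic cylinder in $\bar M$. Both need
the energy $\hbar$, and only $\hbar/2$ is available. Hence the class of
$B_r(z)$ is the class of $w$ plus the classes of small discs about the
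points of $Z'$.

Suppose that $Z'\ne\emptyset$. Then $\eps_\nu/r_\nu\to0$, so
$r_\nu=\delta_\nu$, and $0\in Z'$ by the choice of $z_\nu$. So the energy
that concentrates at $0$ is at most $m-\hbar/2$, and at any other point of
$Z'$ it is at most $m-\hbar$. The induction hypothesis applies to these
points.
\end{proof}

\begin{corollary}\label{cor:JE}
For every $E\ge0$ the set $\{B\in\Gamma\,|\,\om(B)\le E\}$ is finite. There
is a contractible $C^\infty$-neighbourhood $\Jj_E$ of $J_0$ such that, for
$J\in\Jj_E$, the class of every $J$-bubble of energy at most $E$ lies in
$\Gamma$.
\end{corollary}

\begin{proof}
Consider $J_\nu$-bubbles of energy at most $E$ with $J_\nu\to J_0$. Rescale
the $\nu$th bubble so that the complement of $B_{1/\nu}(0)$ has energy and
image diameter less than $1/\nu$. By Lemma~\ref{le:class}, the class is
constant along a subsequence and lies in $\Gamma$. Both assertions follow.
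\end{proof}

{\it From now on we fix $E\ge0$ and assume that $J_z\in\Jj_E$ for all $z$.}
By (H3'), all bubbles of energy at most $E$ then have $c_1\ge0$. We write
$\equiv$ for equality of the coefficients of all $q^B$ with $\om(B)\le E$.
We take the sets $\Jj_E$ to decrease with $E$.

A {\bf neck datum} consists of an invariant function $h$ and a loop
$(J_t)_{t\in S^1}$. Near $\mu^{-1}(0)$ the function $h$ is the pullback of a
$C^2$-small Morse function $\bar h$ on $\bar M$ under the normal projection
for the metric of $J_0$. We require $J_t=J_0$ along the orbits over the
critical points of $\bar h$. A neck datum defines data on $\R\times S^1$,
with $H=h\,dt$ and with $\sigma$ a constant multiple of $ds\wedge dt$. We
also allow perturbations $J_{s,t}$ of $J_t$ that are $1$-periodic in $s$ and
equal to $J_0$ along the critical orbits.

A {\bf surface with ends} is the union of a compact {\bf core} and finitely
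many half-cylinders, each carrying a neck datum. An end is outgoing if
$s\to+\infty$ and incoming if $s\to-\infty$. An outgoing and an incoming end
with the same datum can be glued to form a neck $[0,T]\times S^1$. The
solutions of energy zero on a cylinder are the constants at the critical
points. So, by Lemma~\ref{le:compact}, a solution of finite energy converges
to a critical point on each end, and therefore has a class $B$. Its energy
is at most $\om(B)+c$, where $c$ does not depend on the lengths of the necks
and is small when $H$ is small.

\begin{proposition}\label{prop:limit}
Consider $\eps_\nu$-solutions of bounded energy, with convergent data and
$\eps_\nu\to\eps$. Suppose that they are defined on a fixed surface with
ends, or on surfaces glued from fixed ones with neck lengths tending to
infinity. Then a subsequence has a limit that consists of
\begin{itemize}
\item an $\eps$-solution on each of the fixed surfaces,
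\item a finite chain of $\eps$-solutions on $\R\times S^1$ for each end or
neck, where consecutive solutions have the same limit point,
\item finitely many bubbles, and none if $\eps>0$.
\end{itemize}
For large $\nu$ the class of $u_\nu$ is the sum of the classes of these
components. The same holds, without the assertion about limit points, if
$\eps=0$ and the functions $h$ tend to zero.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:compact} there is a $\delta>0$ with the following property
for large $\nu$. If $[s-1,s+1]\times S^1$ carries energy less than $\delta$,
then the circle at $s$ is small, and it is close to a critical point unless
$h\to0$. The remaining values of $s$ are covered by a bounded number of
intervals of length four. After passing to a subsequence, these intervals
form clusters of bounded diameter whose mutual distances tend to infinity.
Apply Lemmata~\ref{le:compact} and~\ref{le:class} around each core and each
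cluster. The cylinders in between consist of small circles, so they have
class zero.
\end{proof}

\begin{corollary}\label{cor:small}
Fix a surface with ends. If $J-J_0$, $H$, and $\eps\ge0$ are sufficiently
small, then every solution of finite energy has $\om(B)\ge0$. If moreover
the genus is zero and $\om(B)\le E$, then $B\in\Gamma$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:limit} to a sequence of counterexamples with
$(J,H,\eps)\to(J_0,0,0)$. After removal of singularities, each component of
the limit is a $J_0$-bubble or a closed $\bar J_0$-holomorphic curve.
\end{proof}

We call data {\bf small} if Corollary~\ref{cor:small} applies to them.


\section{Pseudoholomorphic curves}\label{sec:hol}

This section concerns only $0$-solutions. A map $\bar u$ from a surface to
$\bar M$ is called {\bf clean} if there is no $z$ such that $\bar u(z)$ lies
on a nonconstant $\bar J_z$-holomorphic sphere of Chern number zero and
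energy at most $E$. The pairs $(z,x)$ with $x$ on such a sphere form a
closed set, by Gromov compactness and Corollary~\ref{cor:JE}. For generic
$J$, and for generic paths of $J$, this set has codimension at least
four~\cite{HS,MS}. So a given map, or a given homotopy between clean maps,
becomes clean after a generic perturbation of $J$.

We choose all neck data small and generic. Then the constants at the
critical points are clean. The nonconstant Floer trajectories with
$\om(B)\le E$ are regular, hence of index at least one, and they are clean
if their index is at most two~\cite{FHS,HS}.

\subsection*{Pieces}

An {\bf average} is a functional $u\mapsto\int\chi(z,u(z))\,\sigma$, where
$\chi$ is smooth and $\G$-invariant and the integral is over the core.
Averages are defined for all $\eps\ge0$. They are continuous under the
convergence of Proposition~\ref{prop:limit}, since they do not see bubbles.

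A {\bf piece} is a surface with ends, possibly closed or disconnected,
equipped with data and with the following structure.
\begin{itemize}
\item On the core, the form $H=H_\tau$ depends smoothly on a parameter
$\tau\in\R^a$, where $a$ is even.
\item There are a constraint $F(\tau,u)\in\R^b$ and a function
$\ell(\tau,u)\ge|\tau|^2$. Both are smooth functions of $\tau$ and of
finitely many averages.
\item There are a number $\eta>0$ and a reference class in $H_2(\bar M;\Z)$.
\end{itemize}
On a piece, $B$ always denotes the class of a solution minus the image of
the reference class. A {\bf solution on the piece} is a parameter $\tau$
together with a solution of finite energy for $H_\tau$ such that
$$
F=0,\qquad \ell\le\eta,\qquad \om(B)\le E.
$$
Its {\bf index} is the index of Floer theory plus $a-b$. It depends only on
the limit points and on $B$, which contributes $2c_1(B)$. We use the same
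formula for $\eps>0$. A solution is {\bf nondegenerate} if the linearization
of the equation and the constraint, with $\tau$ as a variable, is bijective.

A piece is {\bf regular} if all its $0$-solutions have $\om(B)\ge0$ and
nonnegative index, and if those of index zero are nondegenerate and clean
and satisfy $\ell<\eta$. For example, a surface with small generic data,
$a=b=0$, $\ell=0$, and reference class zero is a regular piece.

We write $(X_1,\dots,X_r)$ for a closed surface glued from pieces
$X_1,\dots,X_r$. It inherits their parameters and constraints, in this
order, and one inequality $\ell\le\eta$ from each piece. Reference classes
are added. On a closed surface the linearized equation is complex linear up
to a compact operator, so its determinant line has a canonical orientation.
Together with the orientations of $\R^a$ and $\R^b$ this assigns a
{\bf sign} to each nondegenerate solution.

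Suppose that the pieces are regular and the necks are long. Then, by Floer's
compactness and gluing theorems, the closed surface is again regular. Its
$0$-solutions of index zero correspond to the tuples of such solutions on
the pieces that have matching limits and satisfy $\om(B)\le E$ in total.

Fix an invariant smooth map $\Pi:M\to\R^d$ that induces an embedding of
$\bar M$. Let $\bar u$ be a clean smooth map on a surface with ends, equal
to a critical point near each end. A {\bf pinning} of $\bar u$ is a piece
with reference class $[\bar u]$ and with
$$
\ell(\tau,u)=|\tau|^2+\int_{\rm core}|\Pi(u)-\Pi(\bar u)|^2\sigma,
$$
for which $(0,\bar u)$ is a nondegenerate $0$-solution.

\begin{lemma}\label{le:pin}
Every such map $\bar u$ has a pinning. If $\eta$ is sufficiently small, then
all $0$-solutions on the pinned piece have $B\in\Gamma$, and $(0,\bar u)$ is
the only one of index at most zero. In particular, the piece is regular.
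In compact families $\eta$ can be chosen uniformly.
\end{lemma}

\begin{proof}
Hamiltonian vector fields can be prescribed along the graph of $\bar u$, so
there is an $H_0$ for which $\bar u$ is a solution. By unique continuation,
finitely many variations of $H$ on the core span the cokernel of the
linearized operator. For the same reason, the coordinates of $\tau$ and the
differentials of finitely many averages span the dual of the kernel of the
extended operator. This yields $H_\tau$ and $F$.

Consider $0$-solutions with $\ell\to0$ and pass to a limit as in
Proposition~\ref{prop:limit}. The main component agrees with $\bar u$ on the
core, and hence everywhere. The other components are Floer trajectories and
spheres. They have $\om\ge0$, hence $\om\le E$, so their classes lie in
$\Gamma$. Thus $B\in\Gamma$. Each nonconstant trajectory contributes at
least one to the index, and each sphere at least zero. So if the index is
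at most zero, there are no nonconstant trajectories and all spheres have
Chern number zero. By Gromov compactness, a tree of spheres would be
attached to $\bar u$ or to a constant cylinder. Since these are clean, there
are no spheres. Hence the sequence converges to $(0,\bar u)$ uniformly with
all derivatives, and by nondegeneracy it is eventually constant. The same
argument applies to a convergent sequence of pinnings.
\end{proof}

For pinnings we always take $\eta$ as small as in this lemma.

\subsection*{Floer cohomology}

For a critical point $x$ let $D_x$ and $D'_x$ be pinnings of the constant
map $x$ on a disc with one end, outgoing for $D_x$ and incoming for $D'_x$.
Put $S_x:=(D_x,D'_x)$. Let $|x|$ be the Floer index of the constant map on
$D_x$, without parameters and constraints. For both discs the number $b$ has
the parity of $|x|$.

Let $\rho$ be any homomorphism to $1+R_+$ of degree zero. Let $\CF$ be the
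free module over $R/{\equiv}$ on the critical points, graded by $|x|$. The
Floer differential $\p$ counts trajectories of index one with the weights
$Q^{\bar B}$. We use the coherent orientations determined by the discs $D_x$
\cite{FH}. For a regular piece $Y$ with $k$ incoming ends and reference
class zero define a multilinear form on $\CF$ by
$$
N_Y(x_1,\dots,x_k):=\sum_{\bar u}\sign(\bar u)\,Q^{[\bar u]}.
$$
The sum runs over the $0$-solutions of index zero on
$(D_{x_1},\dots,D_{x_k},Y)$ with long necks. The ends may carry different
neck data.

We use the theorem of Piunikhin, Salamon, and Schwarz~\cite{PSS}; see
also~\cite[Chapter~12]{MS}. Counting discs with one end whose centre lies on
a given cycle defines a degree preserving isomorphism
$$
\Psi:H^*(\bar M;\Z)\otimes(R/{\equiv})\to H^*(\CF,\p).
$$
If $Y$ is the complement of $k$ points in $\Sigma$, with small generic data
and no constraints, then $N_Y$ descends to cohomology and
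\begin{equation}\label{eq:PSS}
N_Y(\Psi a_1,\dots,\Psi a_k)\equiv\GW^\rho_\Sigma(a_1,\dots,a_k).
\end{equation}
In these references semipositivity serves to ensure that the spheres which
can bubble off have $c_1\ge0$. For small data and $\om(B)\le E$ this is
provided by Corollaries~\ref{cor:JE} and~\ref{cor:small}.

\begin{lemma}\label{le:Yy}
Let $Y_y$ be obtained from $D'_y$ by relaxing the inequality to
$\ell\le2\eta$ and adding the constraint $\ell=\eta$. For small generic
$\eta$ this piece is regular, and $N_{Y_y}(c)$ is the coefficient of $y$ in
$\p c$, up to a sign that depends only on $y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:pin}, solutions on $D'_y$ with $\ell=\eta$ have index at
least one. By the proof of that lemma, solutions of index one with
$\ell\to0$ converge to a trajectory of index one ending at $y$, followed by
the constant disc. No sphere appears, because the trajectory is clean. So
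for small $\eta$ all solutions of index one with $\ell\le2\eta$ arise by
gluing, and they are regular and clean. Choose $\eta$ to be a regular value
of $\ell$ on this $1$-manifold. Then $Y_y$ is regular. Its solutions of
index zero form the boundary of the $1$-manifold $\{\ell\le\eta\}$, whose
ends correspond to the trajectories of index one ending at $y$.
\end{proof}


\section{Adiabatic limits}\label{sec:adiabatic}

Let $\Sigma$ be a closed surface glued from pieces and let $\eps>0$ be
small. By Lemma~\ref{le:compact}, the gauge equivalence classes of
$\eps$-solutions of index zero form a compact set. Suppose that all
inequalities $\ell\le\eta$ are strict on this set. After a small generic
perturbation of $H$ and $F$ the solutions are nondegenerate. They have
signs, defined as in Section~\ref{sec:hol}, and we put
$$
Z^\eps(\Sigma):=\sum_{[\tau,u,A]}\sign(\tau,u,A)\,q^{B}.
$$
By the usual cobordism argument~\cite[Sections~4 and~5]{CGMS}, this count is
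invariant under deformations during which the inequalities remain strict.

\medskip
\noindent{\bf Theorem~B.}
{\it {\bf(a)} Let $\bar u$ be a clean map on a closed surface and let
$\Sigma$ be a pinning of $\bar u$. For small $\eps$ the series
$$
m(\bar u):=\sign(\bar u)\,Z^\eps(\Sigma)
$$
is defined, belongs to $1+R_+$, and has degree zero. It depends only on the
homotopy class of $\bar u$ and is multiplicative under disjoint union.

\smallskip
\noindent{\bf(b)} Let $\Sigma$ be glued from regular pieces. There are
$T_0,\eps_0>0$ such that, for all neck lengths at least $T_0$ and all
$\eps\le\eps_0$,
$$
Z^\eps(\Sigma)\equiv\sum_{\bar u}\sign(\bar u)\,m(\bar u)\,q^{B(\bar u)},
$$
where $\bar u$ runs over the $0$-solutions of index zero. The left hand side
is unchanged by sufficiently small perturbations, uniformly in $\eps$ and in
the neck lengths.}

\medskip
Here and below a {\bf perturbation} replaces each loop $J_t$ by a periodic
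family $J_{s,t}$, interpolated inside the cores. It also changes $H$ on the
cores and adds constants to the constraints.

Equivariant classes enter as follows. A {\bf marked disc} $C_\alpha$ is a
disc with one outgoing end and small data, together with a constraint that
we choose after fixing a small $\eps$. Solutions of bounded energy then have
bounded derivatives, and they come close to $\mu^{-1}(0)$ on the core. So
the construction of~\cite[Proposition~12.1]{GS} can be carried out on the
core. It represents evaluation at the centre by a smooth gauge invariant map
$\ev$ to a finite dimensional approximation of $M\times_\G\EG$, and $\ev$
depends only on the restriction of $(u,A)$ to the core. Choose a locally
finite smooth cycle with cooriented simplices that is dual to $\alpha$. The
constraint is that $\ev$ lies on this cycle. It lowers the index by
$\deg\alpha$, and a solution is counted with the multiplicity of the simplex
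it meets. A perturbation also moves the cycle.

Let $\Sigma$ be glued from regular pieces and marked discs, and distinguish
one of its necks, of length $T$. Cut this neck, and attach $D'_x$ to the
outgoing end and $D_x$ to the incoming end. We call the result $\Sigma_x$.
Its pieces are ordered as in $\Sigma$, followed by $D_x$ and $D'_x$. The two
new necks, and the neck of $S_x$, are given the length $T$.

\medskip
\noindent{\bf Theorem~C.}
{\it Fix a sufficiently small $\eps>0$ and a sufficiently small generic
perturbation. If all neck lengths are sufficiently large integers, then the
following counts are defined and satisfy}
$$
Z^\eps(\Sigma)\equiv\sum_x(-1)^{|x|}\,\frac{Z^\eps(\Sigma_x)}{Z^\eps(S_x)}.
$$

The denominators are units by Theorem~B. A map that is clean for $E$ is
clean for every smaller bound. So the multiplicities for different $E$ are
compatible, and they define a series $m(\bar u)\in1+R_+$ for every smooth
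map $\bar u$.

\medskip
\noindent{\bf Theorem~D.}
{\it Let $\lambda$ be the multiplicity of a constant map on $S^2$. There is
a homomorphism $\rho:H_2(\bar M;\Z)\to1+R_+$ such that
$$
m(\bar u)=\lambda^{\chi(\Sigma)/2}\rho([\bar u])
$$
for every closed oriented surface $\Sigma$ and every map
$\bar u:\Sigma\to\bar M$.}


\section{Proof of Theorem~B}\label{sec:B}

\begin{lemma}\label{le:positive}
Consider $\eps_\nu$-solutions with $\om(B)\le E$ on the cylinder, on a
regular piece, or on surfaces glued from regular pieces with neck lengths
tending to infinity. Assume that $\eps_\nu$ and the perturbations tend to
zero. Then every component of a limit has $0\le\om(B)\le E$. Assume also
that the index is at most zero. Then the limit has index zero on each piece,
it contains no nonconstant Floer trajectory, and all its bubbles have Chern
number zero.
\end{lemma}

\begin{proof}
The conditions $F=0$ and $\ell\le\eta$ pass to the limit. So every component
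has $\om(B)\ge0$, by regularity and Corollary~\ref{cor:small}, and hence
also $\om(B)\le E$. The index is the sum of the contributions of the
components. A piece contributes at least zero, a nonconstant trajectory at
least one, and a bubble $2c_1\ge0$.
\end{proof}

Arguing by contradiction, and using Lemma~\ref{le:pin} and
Corollary~\ref{cor:small}, we obtain the following consequence.

\begin{corollary}\label{cor:eps}
Let $\eps$ and the perturbation be sufficiently small.
\begin{description}
\item[(i)] All solutions on a regular piece have $\om(B)\ge0$. On a pinned
piece, a marked disc, or the cylinder, all solutions with $\om(B)\le E$ have
$B\in\Gamma$.
\item[(ii)] Consider a solution with $\om(B)\le E$ and index at most zero.
On a regular piece it satisfies $\ell<\eta$. On a pinned piece it has the
same limit points as the pinned map. On the cylinder its two limit points
are equal.
\end{description}
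\end{corollary}

\begin{proof}[Proof of Theorem~B]
There are five steps.

\step{1}{For a pinning, $Z^\eps$ is defined for small $\eps$, lies in $R$,
and has degree zero. It is independent of $\eps$ and $\eta$, and constant in
smooth families of pinnings.}
By Lemmata~\ref{le:positive} and~\ref{le:pin}, the $\eps$-solutions of index
zero converge, as $\eps\to0$, to $(0,\bar u)$ with bubbles of Chern number
zero. Hence $\ell\to0$ uniformly on these solutions, and their classes
satisfy $B\in\Gamma$ and $c_1(B)=0$. This holds uniformly in compact
families, so the assertion follows from deformation invariance. For the
product of two pinnings on a disjoint union, it shows that a solution has
index zero on each part. So the counts multiply.

\step{2}{For fixed data and fixed $H_0$, the series $m(\bar u)$ does not
depend on the pinning.}
Two operations change $Z^\eps$ and $\sign(\bar u)$ by the same sign. One is
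to compose $F$ with a linear automorphism. The other is to add parameters
together with the constraint that they vanish. Given two pinnings
$(H_\tau,F)$ and $(H'_{\tau'},F')$, we may therefore replace them by pinnings
with the common family $H_\tau+H'_{\tau'}-H_0$ and the constraints
$(F,\tau')$ and $(F',\tau)$. The differentials of both constraints restrict
to isomorphisms on the kernel of the linearized equation. After composing
one constraint with a linear automorphism, we may assume that these
restrictions agree. Then the convex combinations of the two constraints
form a family of pinnings, and Step~1 applies.

\step{3}{The series $m(\bar u)$ depends only on the homotopy class of
$\bar u$.}
Two homotopic clean maps, with arbitrary data, can be joined by a smooth
path of clean maps $\bar u_r$ and data. The forms $H_0$ for which $\bar u_r$
is a solution form an affine space, so we can include them in the path. A
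pinning at $r=r_1$ extends to nearby values of $r$: keep the differences
$H_\tau-H_0$ and subtract $F(0,\bar u_r)$ from $F$. By Steps~1 and~2,
$m(\bar u_r)$ is locally constant.

\step{4}{The constant term $m_0(\bar u)$ of $m(\bar u)$ is one.}
We may take $E=0$ and assume that the surface is connected. Then no
condition on Chern numbers is used, every map is clean, and $J$ need not be
close to $J_0$. Moreover, the energy identity shows that the energies of the
solutions counted by $m_0$ tend to that of $\bar u$. So no energy
concentrates, and $e$ is uniformly bounded on these solutions. Asphericity
is not needed for this conclusion, because a sphere in the ambient manifold
would also absorb energy. Hence Steps~1--3 define $m_0$ for
$M':=M\times\C P^3$, where $\G$ acts trivially on the second factor.

Let $v$ be a holomorphic embedding of the surface into $\C P^3$ of large
degree, and put $\bar w:=(\bar u,v)$. Product data and a product pinning
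show that $m_0(\bar w)=m_0(\bar u)$. Scale the symplectic form on $\C P^3$
so that $\bar w$ is a symplectic immersion. Then we can choose compatible
structures $\bar J_z$ on $\bar M\times\C P^3$ for which $\bar w$ is
holomorphic with $H=0$. The first derivatives of $\bar J_z$ at $\bar w(z)$
are still free. Since $d\bar w$ vanishes nowhere, they can be used to
prescribe the zeroth order term of the linearized operator
\cite[Lemma~3.2.2]{MS}. The pullback of the tangent bundle has large degree,
so it has a holomorphic structure with $H^1=0$. Thus we can make $\bar w$
regular. It then persists when we replace $J$ by a generic nearby family.

For generic $J$, $H=0$, and a nontorsion class, Gaio and Salamon prove the
following under (H1) alone \cite[Theorems~B and~D, Proposition~12.3]{GS}.
Given $c_0$, for small $\eps$ there is an orientation preserving embedding
$\Tt^\eps$ of the space of curves with derivative bounded by $c_0$ into the
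moduli space of $\eps$-solutions. As $\eps\to0$, the solutions
$\Tt^\eps(\bar v)$ converge uniformly to $\bar v$. If $c_0$ is large in
terms of $C$, then the image of $\Tt^\eps$ contains every solution with
$e\le C$.

Pin the regular curve $\bar w$ without parameters. Then $Z^\eps$ is the
degree of $F\circ\Tt^\eps$ on a neighbourhood of $\bar w$ in the moduli space
of curves. This equals the local degree of $F$, which is $\sign(\bar w)$.
So $m_0=1$, and (a) is proved.

\step{5}{We prove (b).}
By Lemma~\ref{le:positive}, the inequalities $\ell\le\eta$ are strict on all
solutions of index zero, provided that the necks are long and that $\eps$
and the perturbation are small. So $Z^\eps(\Sigma)$ does not change if we
first remove the perturbation, then move the neck lengths to a fixed large
value, and finally let $\eps$ tend to zero. The closed surface is regular.
By Lemma~\ref{le:positive} again, each $\eps$-solution of index zero is then
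close, up to bubbles, to one of the finitely many $0$-solutions $\bar u$ of
index zero. After a translation of $\tau$, the parameters and constraints of
$\Sigma$ form a pinning of $\bar u$. So the solutions near $\bar u$
contribute $\sign(\bar u)m(\bar u)q^{B(\bar u)}$.
\end{proof}


\section{Linear estimates}\label{sec:linear}

In this section and the next, $\eps>0$ is fixed. Both $\eps$ and the
perturbation are so small that Corollary~\ref{cor:eps} holds for the pieces
and marked discs of $\Sigma$ and for all $D_x$ and $D'_x$.

Choose a point $\tilde x$ on each critical orbit and a slice for the action
through $\tilde x$. A pair $(u,A)$ with values near this orbit has a unique
gauge in which $u$ takes values in the slice. We call it the {\bf slice
gauge}. By Lemma~\ref{le:compact}(iii), a solution of finite energy converges
in this gauge, with all derivatives, to a constant $(\tilde x,0)$ on each
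end.

The {\bf cells} of a surface are the cores and the segments
$[j,j+1]\times S^1$, $j\in\Z$, of its necks and ends. Fix $p>2$, and let
$\|\cdot\|_k$ be the supremum of the $W^{k,p}$-norms over all cells. On
noncompact surfaces we use sections whose norms on the cells tend to zero at
infinity. Let $\Dd_w$ be the linearization at a solution $w$ of the
equations and constraints, augmented by the Coulomb gauge condition as
in~\cite[Section~4]{GS}.

At a constant $(\tilde x,0)$ on the cylinder this operator has constant
coefficients, and we denote it by $\Dd_x$. By the choice of $h$ and $J$ it is
the direct sum of two operators. The first is the Floer operator of $\bar h$
at $x$, which is invertible. The second acts on the connection and on
$\im L_{\tilde x}\oplus\im J_0L_{\tilde x}$. Its products with its adjoint
are Laplacians plus positive definite terms of order zero
\cite[Lemma~4.3]{GS}, so it is also invertible. It follows that $\Dd_w$ is
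Fredholm on every surface with ends, and that the bounded elements of its
kernel decay exponentially.

The Fredholm index of $\Dd_w$ is the index of Section~\ref{sec:hol}. Indeed,
both are additive under gluing, and they agree on closed
surfaces~\cite{CGMS}. They also agree for a constant on a disc with one end,
where the second summand is again invertible.

\begin{lemma}\label{le:trans}
For a generic perturbation, $\Dd_w$ is onto for every solution $w$ on a
piece, a marked disc, or the cylinder.
\end{lemma}

\begin{proof}
We first ignore the constraints. An element of the cokernel is a triple
$(\xi',\phi',\psi')$, where $\xi'$ is a $(0,1)$-form and $\phi',\psi'$ take
values in $\g$. It satisfies $2D^*\xi'+L_u\phi'+JL_u\psi'=0$, where $D$ is
the Cauchy--Riemann operator \cite[Section~4]{GS}. Suppose that $\xi'$
vanishes on an open set that is mapped into $U$. Then $\phi'$ and $\psi'$
vanish there by~(\ref{eq:inj}), and by unique continuation the triple
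vanishes on that component. By the Sard--Smale theorem, it suffices to find
such an open set whenever $\xi'$ is orthogonal to all variations of the
perturbation.

For a piece or a marked disc, take an open subset of each component of the
core that is mapped into $U$. The Hamiltonian vector fields of invariant
functions span $\ker d\mu$ there, and $\ker d\mu+J\ker d\mu=TM$
by~(\ref{eq:inj}). So $\xi'$ vanishes on this set. The constraints then
become transverse after adding generic constants and moving the cycles.

On the cylinder we may assume that $w$ is not constant. We need a unique
continuation principle for $\hat u$. Where $u$ takes values in $U$, put it
into a local slice and write $A=A_s\,ds+A_t\,dt$. By~(\ref{eq:inj}), the
first equation in~(\ref{eq:eps}) expresses $A$ as a smooth function of
$(z,\hat u,d\hat u)$. Apply $\p_s-J\p_t$ to that equation, and use the second
equation to eliminate $\p_sA_t-\p_tA_s$. The remaining derivatives of $A$
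occur in the term $L_u(\p_sA_s+\p_tA_t)$, which is tangent to the orbit.
Hence, in coordinates on $U/\G$,
$$
\Delta\hat u=\Theta(z,\hat u,d\hat u)
$$
for a smooth function $\Theta$. Aronszajn's theorem applies to the
difference of two such maps.

Choose a half-cylinder $[s_0,\infty)\times S^1$ that is mapped into $U$. By
unique continuation $\hat u$ is not constant on it. We claim that none of
the closed subsets
$$
\{\hat u(z)\mbox{ is critical}\},\qquad
\{d_{H,A}u(z)=0\},\qquad
\{\hat u(z+k)=\hat u(z)\},\quad k\in\Z\setminus\{0\},
$$
of the half-cylinder has an interior point. For the first set this is clear.
Near an interior point of the second we have $L_uF_A=0$, so $\mu(u)=0$, and
$\hat u$ is an orbit of the flow of $\bar h$ that does not depend on $s$.
Such an orbit defines a solution for every $J$. For the third set, note that
the translate of $w$ by $k$ is a solution. In both cases unique continuation
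shows that $\hat u$ is periodic in $s$ on the half-cylinder. Since it
converges, it is constant, a contradiction.

By Baire's theorem there is a point $z$ outside all these sets. Since the
limits of $\hat u$ are critical, $\hat u(z)$ has positive distance from all
the points $\hat u(z+k)$, $k\ne0$. So a periodic variation of $J$ supported
near $(z,\hat u(z))$ changes the equation for $w$ only near $z$. Since
$d_{H,A}u(z)\ne0$, the change at $z$ is arbitrary \cite[Lemma~3.2.2]{MS}.
The same holds at all points near $z$, so $\xi'$ vanishes there.
\end{proof}

Fix such a perturbation. Then there are no solutions of negative index on
the pieces, the marked discs, or the cylinder. Those of index zero are
nondegenerate, so they form a countable set.

\begin{lemma}\label{le:uniform}
Consider solutions of index at most zero on $\Sigma$, $\Sigma_x$, or $S_x$,
with integer neck lengths tending to infinity. Then all components of every
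limit have index zero. There are constants $c,\delta_1>0$ such that, for all
sufficiently long necks, every solution $w$ of index zero has the following
properties.
\begin{description}
\item[(i)] The operator $\Dd_w$ is bijective, and
$\|\zeta\|_1\le c\|\Dd_w\zeta\|_0$.
\item[(ii)] Every solution within $\|\cdot\|_1$-distance $\delta_1$ of $w$
is gauge equivalent to $w$.
\item[(iii)] On each piece $\ell\le\eta-\delta_1$. On each marked disc the
intersection with the cycle lies in a top simplex, at distance at least
$\delta_1$ from its boundary.
\end{description}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:limit} a limit has no bubbles. By
Corollary~\ref{cor:eps} its components have $\om(B)\ge0$, and hence
$\om(B)\le E$. Their indices are nonnegative by Lemma~\ref{le:trans}, so they
all vanish. Assertion (iii) follows from this and
Corollary~\ref{cor:eps}(ii).

Suppose that $\|\zeta_\nu\|_1=1$ and $\|\Dd_{w_\nu}\zeta_\nu\|_0\to0$ along
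such a sequence. By the local elliptic estimate, either the parameter
component of $\zeta_\nu$ or its $L^p$-norm on some cell is bounded away from
zero. Pass to the limit around that core or cell. We obtain a nonzero
bounded element in the kernel of the operator of a solution of index zero,
possibly a constant one. This element decays, which contradicts
nondegeneracy. So the estimate in (i) holds, and $\Dd_w$ is bijective because
its index is zero.

The same argument gives a uniform bound for the inverse of
$d_A^*d_A+\eps^{-2}L_u^*L_u$. Our norms are defined cell by cell, and on each
cell the solutions are bounded in $C^\infty$ up to gauge. So the quadratic
estimates for the equations and for the gauge action are uniform. Hence a
solution sufficiently close to $w$ can be put into Coulomb gauge relative to
$w$, and it then equals $w$ by (i). This proves (ii).
\end{proof}

In particular the counts in Theorem~C are defined. Applying the first
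assertion to each connected component, we see that they are multiplicative
under disjoint union.


\section{Proof of Theorem~C}\label{sec:C}

We consider the distinguished neck of $\Sigma$, the neck of $S_x$, and the
two new necks of $\Sigma_x$. Each is a copy of $[0,T]\times S^1$. All
solutions have index zero. We shall choose a large integer $L$, and then
take the necks long in terms of $L$. The symbol $o(1)$ denotes a quantity
that tends to zero as $L\to\infty$, uniformly in the solutions and in the
neck lengths.

\step{1}{There are $\delta,\gamma>0$ with the following properties. For long
necks, no cell of a neck carries an energy in
$[\delta-\gamma,\delta+\gamma]$. If all cells in $[j-2L,j+2L]\times S^1$ have
energy less than $\delta$, then on $[j-L,j+L]\times S^1$ the solution is, in
slice gauge, $o(1)$-close in $C^2$ to a constant.}
Let $\delta$ be small. A solution of finite energy on the cylinder whose
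cells all have energy at most $\delta$ is uniformly close to a constant, by
Lemma~\ref{le:compact}. Since $\Dd_x$ is invertible, it is constant. By
compactness this gives the second property.

The energies of the cells of all solutions of index zero on the pieces, the
marked discs, and the cylinder form a countable set. Choose $\delta$ outside
this set. If no $\gamma$ existed, Lemma~\ref{le:uniform} would give a limit
component of index zero with a cell of energy exactly $\delta$.

\medskip
We call a cell {\bf hot} if its energy exceeds $\delta$. The number of hot
cells on a neck is bounded by a constant $K$ that does not depend on $L$ or
$T$. We call an integer $j\in[2L,T-2L]$ {\bf free} for a neck if
$[j-2L,j+2L]\times S^1$ contains no hot cell.

\step{2}{For large $L$ and long necks, the constant in Step~1 is the same for
all free integers on a given neck. On the necks of $S_x$ and $\Sigma_x$ it is
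$x$.}
Otherwise take counterexamples with $L$ and the neck lengths tending to
infinity. The constants in question are limit points of components of the
limit, and these components have index zero. By Corollary~\ref{cor:eps}(ii),
each component on the cylinder has equal limit points, and the components on
$D_x$ and $D'_x$ have the limit point $x$. This is a contradiction.

\medskip
We call this critical point the {\bf label} of the solution. Write
$Z^\eps(\Sigma;x)$ for the contribution to $Z^\eps(\Sigma)$ of the solutions
with label $x$.

\step{3}{There is a bijection, preserving the class $B$, between the
solutions on $\Sigma\sqcup S_x$ with label $x$ and the solutions on
$\Sigma_x$.}
Let $w$ be a solution on $\Sigma\sqcup S_x$ with label $x$. If
$T\ge4L(2K+1)$, then some integer is free for both necks. Let $j$ be the
smallest one. Put both necks into slice gauge on $[j-L,j+L]\times S^1$. Join
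the left part of each neck to the right part of the other, interpolating
with a cutoff function on $[j,j+1]\times S^1$. This gives a configuration
$\tilde w$ on $\Sigma_x$ in the same class. It satisfies the constraints, and
it solves the equations up to an error $o(1)$.

We compare $\Dd_{\tilde w}$ with $\Dd_w$. Use the slice gauge and a complex
trivialization of $TM$ near $\tilde x$. On the two copies of
$[j-L,j+L]\times S^1$ a section along $w$ is then a pair
$(\zeta_1,\zeta_2)$, where $\zeta_1$ lives on $\Sigma$ and $\zeta_2$ on
$S_x$. Choose a function $\theta(s)$ that increases from $0$ to $\pi/2$ on
$[j-L,j+L]$, is constant near the endpoints, and satisfies
$|\theta'|\le1/L$. Define
$$
V(\zeta_1,\zeta_2):=
(\cos\theta\,\zeta_1-\sin\theta\,\zeta_2,\;
 \sin\theta\,\zeta_1+\cos\theta\,\zeta_2).
$$
At the right endpoint this is $(-\zeta_2,\zeta_1)$. Extend $V$ by $-1$ on
the part of $S_x$ to the right of the segment, including the parameters and
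constraints of $D'_x$, and by the identity everywhere else. Then $V$ maps
sections along $w$ isomorphically to sections along $\tilde w$. On the two
segments all operators are $o(1)$-close to $\Dd_x$, and $\Dd_x\oplus\Dd_x$
commutes with constant real rotations. Hence
\begin{equation}\label{eq:V}
\|V^{-1}\Dd_{\tilde w}V-\Dd_w\|=o(1).
\end{equation}
By Lemma~\ref{le:uniform}(i), $\Dd_{\tilde w}$ has a uniformly bounded
inverse. The implicit function theorem now gives a solution $w'$ on
$\Sigma_x$ at distance $o(1)$ from $\tilde w$. By
Lemma~\ref{le:uniform}(iii) it satisfies the inequalities $\ell<\eta$ and
meets the same simplices as $w$. The same construction defines a map in the
opposite direction, because by Step~2 both new necks of $\Sigma_x$ have the
label $x$.

The passage from $w$ to $w'$ changes the energy of each cell by $o(1)$, and
this is less than $\gamma$ for large $L$. By Step~1, the set of positions at
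which at least one of the two necks has a hot cell is therefore the same for
$w$ and $w'$. So the reverse construction, applied to $w'$, uses the same
integer $j$. The gauge transformation that puts $w'$ into slice gauge near
$j$ relates two pairs that are $o(1)$-close to $(\tilde x,0)$ in $W^{1,p}$.
Hence it is $o(1)$-close to the identity in $W^{2,p}$ and can be cut off.
Thus the reverse construction yields a solution at distance $o(1)$ from $w$.
By Lemma~\ref{le:uniform}(ii) it is gauge equivalent to $w$. By symmetry the
two maps are inverse to each other.

\step{4}{The bijection multiplies signs by $(-1)^{|x|}$.}
By~(\ref{eq:V}), the operators $\Dd_w$ and $V^{-1}\Dd_{\tilde w}V$ are joined
by a path of bijective operators, and so are $\Dd_{\tilde w}$ and
$\Dd_{w'}$. On sections $V$ is complex linear, so it preserves the canonical
orientations. On the parameters and constraints of $D'_x$ it acts by $-1$.
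This contributes the sign $(-1)^{a+b}=(-1)^{|x|}$.

\medskip
Steps~3 and~4 give
$Z^\eps(\Sigma;x)\,Z^\eps(S_x)\equiv(-1)^{|x|}Z^\eps(\Sigma_x)$. Divide by
$Z^\eps(S_x)$ and sum over $x$.
\qed


\section{Proof of Theorem~D}\label{sec:D}

Fix $E$ and a neck datum. Suppose that $\bar u$ is equal to a critical point
$x$ on an annulus. Let $\bar u'$ be obtained by removing the annulus and
attaching two discs that are mapped to $x$. We claim that
\begin{equation}\label{eq:surgery}
m(\bar u')\equiv\lambda\,m(\bar u).
\end{equation}
Choose the data so that the annulus is a neck and $\bar u$ is clean. Cut the
neck, and pin $\bar u$ on the resulting surface with two ends. Let $\Sigma$
be obtained by gluing these ends together again. By Lemma~\ref{le:pin}, each
of $\Sigma$, $\Sigma_x$, and $S_x$ has exactly one $0$-solution of index
zero, namely $\bar u$, $\bar u'$, and the constant map. For $y\ne x$ the
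surface $\Sigma_y$ has none. So Theorems~B(b) and~C give
$m(\bar u')\equiv\pm\lambda m(\bar u)$. The sign is positive because all
three series have constant term one. This proves~(\ref{eq:surgery}) for
every $E$.

Define $\rho(\bar u):=\lambda^{-\chi(\Sigma)/2}m(\bar u)$. This is a homotopy
invariant. It is multiplicative under disjoint union and equal to one on
constant spheres. By~(\ref{eq:surgery}) it is unchanged by the above
surgery, which raises the Euler characteristic by two.

An oriented bordism between two maps to $\bar M$ is a composition of
bordisms with one handle each. Since $\bar M$ is connected, a homotopy makes
the map equal to $x$ on the handle. A $2$-handle then effects the above
surgery, and a $1$-handle its inverse. A $0$-handle or $3$-handle creates or
removes a constant sphere. Hence $\rho$ is a homomorphism on the second
oriented bordism group of $\bar M$, and this group is $H_2(\bar M;\Z)$.
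\qed


\section{Proof of Theorem~A}\label{sec:A}

Let $\lambda$ and $\rho$ be given by Theorem~D. They have degree zero by
Theorem~B. Fix $E$ and a small generic neck datum. In each of the following
steps finitely many pieces are involved. We choose these first, then a small
$\eps$, then a small generic perturbation, and finally long necks. For a
homogeneous class $\alpha\in H^*_\G(M;\Z)$ define
$$
c_\alpha:=\sum_x\frac{Z^\eps(C_\alpha,D'_x)}{Z^\eps(S_x)}\;x.
$$
The coefficients lie in $R$, by Corollary~\ref{cor:eps}(i) and
Proposition~\ref{prop:limit}, so $c_\alpha\in\CF$. A solution counted in the
numerator satisfies $|x|+2c_1(B)=\deg\alpha$, so $c_\alpha$ has the same
degree as $\alpha$.

\step{1}{Let $Y$ be a connected regular piece of genus $g$ with $k$ incoming
ends and reference class zero. Then}
\begin{equation}\label{eq:main}
Z^\eps(C_{\alpha_1},\dots,C_{\alpha_k},Y)
\equiv\lambda^{1-g}N_Y(c_{\alpha_1},\dots,c_{\alpha_k}).
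\end{equation}
Apply Theorem~C to the $i$th neck. The surface $\Sigma_x$ is the disjoint
union of $(C_{\alpha_i},D'_x)$ and the original surface with $C_{\alpha_i}$
replaced by $D_x$. Only critical points with $|x|=\deg\alpha_i$ modulo two
contribute. To write $Z^\eps(\Sigma_x)$ as a product we must interchange the
constraints of $C_{\alpha_i}$ and $D_x$. These are two blocks of the same
parity, so the interchange has the sign $(-1)^{|x|}$. It cancels the sign in
Theorem~C, and we obtain
$$
Z^\eps(\dots,C_{\alpha_i},\dots)\equiv
\sum_x\frac{Z^\eps(C_{\alpha_i},D'_x)}{Z^\eps(S_x)}\,Z^\eps(\dots,D_x,\dots).
$$
After $k$ such replacements all pieces are regular. By Theorems~B(b) and~D,
$$
Z^\eps(D_{x_1},\dots,D_{x_k},Y)\equiv\lambda^{1-g}N_Y(x_1,\dots,x_k).
$$
This proves~(\ref{eq:main}).

\step{2}{The cochain $c_\alpha$ is closed.}
Let $Y_y$ be the piece of Lemma~\ref{le:Yy}. On the sphere $(C_\alpha,Y_y)$
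deform the constraint $\ell=\eta$ to $\ell=r$, where $r$ decreases from
$\eta$ to $-1$. The inequality $\ell\le2\eta$ remains strict, and for $r=-1$
there is no solution. Hence $Z^\eps(C_\alpha,Y_y)=0$. By~(\ref{eq:main}) and
Lemma~\ref{le:Yy}, the coefficient of $y$ in $\p c_\alpha$ vanishes.

\medskip
Define $\phi(\alpha)$ to be the class $\Psi^{-1}[c_\alpha]$ modulo torsion.
For the moment it may depend on our choices.

\step{3}{The identity~(\ref{eq:A}) holds for the coefficients of all $q^B$
with $\om(B)\le E$.}
Let $Y$ be the complement of $k$ points in $\Sigma$, with small generic data
and no constraints. The left hand side of~(\ref{eq:main}) counts the
intersections of the vortex moduli spaces of a closed surface of genus $g$
with cycles dual to $\alpha_1,\dots,\alpha_k$. The $k$ evaluation maps are
homotopic. So this count is
$\Phi_\Sigma(\alpha_1\smile\cdots\smile\alpha_k)$; compare Step~3
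in~\cite[Section~12]{GS}. The right hand side is evaluated
by~(\ref{eq:PSS}).

\step{4}{We have $\phi(\alpha)=\kappa(\alpha)$ modulo $R_+$.}
We take $E=0$, so that only the class $B=0$ occurs in genus zero. Let $Y$ be
a disc with an incoming end and small generic data, and let $\av(u)\in\R^d$
be the mean of $\Pi(u)$ over its core. Solutions in the class zero have small
energy when $H$ is small, whatever the length of the neck. By
Lemma~\ref{le:compact}, $\av(u)$ then lies in a compact subset of a tubular
neighbourhood of $\bar M$. We assume that all our data are small enough for
this.

Let $W\subset\bar M$ be a closed cooriented submanifold with dual class
$\beta$. Impose on $Y$ the constraint that the point of $\bar M$ nearest to
$\av(u)$ lies in $W$. This is a closed condition, locally of the form $F=0$,
so Theorems~B and~C and Step~1 apply to it. For generic data it defines a
regular piece $Y_W$.

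On the sphere $(C_\alpha,Y_W)$ deform $H$ linearly to zero. The energy stays
small, so the count is unchanged. For $H=0$ the solutions in the class zero
are the constants, and they form a regular moduli space equal to $\bar M$.
Hence
$$
Z^\eps(C_\alpha,Y_W)\equiv\int_{\bar M}\kappa(\alpha)\smile\beta.
$$
Floer's gluing theorem and the same deformation for $0$-solutions give
$N_{Y_W}(\Psi a)\equiv\int a\smile\beta$ for every $a$. By~(\ref{eq:main}),
$\kappa(\alpha)$ and the constant term of $\phi(\alpha)$ have the same
pairing with $\beta$. By Thom's theorem the classes $\beta$ span
$H^*(\bar M;\Q)$, and Step~4 follows.

\step{5}{The class $\phi(\alpha)$ does not depend on the choices, provided
that $\eps$ and the perturbation are sufficiently small and the necks are
sufficiently long. It is additive in $\alpha$.}
Apply Step~3 with $\Sigma=S^2$ and $k=2$. The two ends of $Y$ may carry
different neck data, perturbations, and neck lengths. They may also carry
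different constant multiples of the area form. If these multiples vary in a
compact interval, then all bounds on $\eps$ and on the perturbation are
uniform, because they were obtained from sequences with convergent data. The
equations depend only on $\eps^{-2}\sigma$. So the two cochains
in~(\ref{eq:main}) may be computed with different small values of $\eps$
whose ratio lies in $[1/2,2]$. If $\phi$ and $\phi'$ denote the results of
two such sets of choices, we obtain
\begin{equation}\label{eq:mixed}
\lambda\int_{\bar M}\phi(\alpha)\smile\phi'(\beta)
\equiv\Phi_{S^2}(\alpha\smile\beta).
\end{equation}
Let $\beta$ run over finitely many equivariant classes whose images under
$\kappa$ form a basis of $H^*(\bar M;\Q)$. By Step~4 the classes
$\phi'(\beta)$ form a basis over $R_\Q/{\equiv}$. So~(\ref{eq:mixed})
determines $\phi(\alpha)$ in terms of the second set of choices alone.
Therefore $\phi(\alpha)$ is unchanged when $\eps$ is replaced by any number
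in $[\eps/2,\eps]$ and the perturbation, the cycle, and the neck length are
changed. By iteration it is constant for small $\eps$. Comparing two neck
data at the same small $\eps$ shows that it does not depend on the neck datum
or on the discs either. Additivity also follows from~(\ref{eq:mixed}).

\medskip
Choices that are admissible for $E$ are admissible for every smaller bound.
By Step~5, the classes $\phi(\alpha)$ for different $E$ are therefore
compatible. They define a degree preserving additive map
$\phi:H^*_\G(M;\Z)\to H^*(\bar M)\otimes R$ that does not depend on $\Sigma$
or $k$. By Steps~3 and~4 it has the required properties.
\qed


\appendix

\section{The second Hirzebruch surface}\label{app:F2}

The vortex counts in this appendix are of a well known type; compare
\cite{MP}. Let $\G=T^2$, so that $H^*_\G(\C^4;\Z)=\Z[x,y]$, and let $\G$ act
on $\C^4$ with the weights
$$
x,\qquad x,\qquad y-2x,\qquad y.
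$$
Reduce at a level in the interior of the cone spanned by $x$ and $y$. Then
(H1) and (H2) hold with $J_0=i$, and $\bar M$ is the second Hirzebruch
surface. Write $B=(d,e)$, where $d=\langle x,B\rangle$ and
$e=\langle y,B\rangle$, and put $q^B=q_1^dq_2^e$. Then $c_1(B)=2e$, so the
minimal Chern number is $N=2$.

On $\mu^{-1}(0)$ we have $(z_1,z_2)\ne0$ and $(z_3,z_4)\ne0$. A coordinate of
a bubble that is nonzero at infinity is a holomorphic section of a line
bundle whose degree is its number of zeros. Hence $d\ge0$, and $e\ge2d$ or
$e\ge0$. Thus $e\ge0$, and (H3') holds.

Over $S^2$ the vortex moduli space is the toric quotient of the space of
holomorphic sections of four line bundles, of degrees $d,d,e-2d,e$. Their
first cohomology gives the obstruction bundle~\cite{CS}. We need four cases.
\begin{itemize}
\item For $B=0$ the moduli space is $\bar M$, and $\int y^2=2$.
\item For $B=(d,0)$ with $d\ge1$ it is $\C P^{2d+1}$. Here $y=0$, and the
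obstruction bundle has the Euler class $(-2x)^{2d-1}$.
\item For $B=(0,1)$ it is a $\C P^3$-bundle over $\C P^1$, with the
relations $x^2=0$ and $y^2(y-2x)^2=0$. Hence $\int y^4=4$.
\item For $B=(1,1)$ it is $\C P^3\times\C P^1$, with $y^2=0$. Hence
$\int y^4=0$.
\end{itemize}
In particular
$$
\Phi_{(1,0),S^2}(x\smile x)=-2,\qquad
\GW_{(1,0),S^2}(\kappa(x),\kappa(x))=0,
$$
although $\deg x<2N$. So the identity of~\cite{GS} fails without
monotonicity.

Now let $\lambda,\rho,\phi$ have the properties listed in Theorem~A. The
manifold $\bar M$ is deformation equivalent to $S^2\times S^2$, with rulings
in the classes $A=(0,1)$ and $A'=(1,1)$. The dual basis $a,a'$ of
$H^2(\bar M)$ satisfies
$$
a*a=Q^A,\qquad a'*a'=Q^{A'},\qquad \int_{\bar M}a*a'=1.
$$
We have $\kappa(y)=a+a'$, so $\phi(y)=va+v'a'$ with
$v,v'\in1+q_1\Z[[q_1]]$. Equation~(\ref{eq:A}) for $y^2$ gives
$\lambda vv'=1$. For $y^4$ it then gives
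$$
\Phi_{S^2}(y^4)=4\bigl(v^2Q^A+v'^2Q^{A'}\bigr).
$$
Comparing with the list above, we find that $v^2\rho(A)+q_1=1$ modulo
$q_1^2$. Hence the coefficient of $q_1$ in $\rho(A)$ is odd, and $\rho\ne1$.


\begin{thebibliography}{CGMS}
\small

\bibitem[B]{Ba} S.~Bauer,
A stable cohomotopy refinement of Seiberg--Witten invariants: II,
{\it Invent. Math.} {\bf 155} (2004), 21--40.

\bibitem[CW]{CW} B.~Chen and B.-L.~Wang,
$L^2$-moduli spaces of symplectic vortices on Riemann surfaces with
cylindrical ends, arXiv:1405.6387.

\bibitem[CGMS]{CGMS} K.~Cieliebak, A.R.~Gaio, I.~Mundet i Riera, and
D.A.~Salamon, The symplectic vortex equations and invariants of Hamiltonian
group actions, {\it J. Symplectic Geom.} {\bf 1} (2002), 543--645.

\bibitem[CGS]{CGS} K.~Cieliebak, A.R.~Gaio, and D.A.~Salamon,
$J$-holomorphic curves, moment maps, and invariants of Hamiltonian group
actions, {\it Int. Math. Res. Not.} (2000), 831--882.

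\bibitem[CS]{CS} K.~Cieliebak and D.A.~Salamon,
Wall crossing for symplectic vortices and quantum cohomology,
{\it Math. Ann.} {\bf 335} (2006), 133--192.

\bibitem[CK]{CK} I.~Ciocan-Fontanine and B.~Kim,
Higher genus quasimap wall-crossing for semi-positive targets,
arXiv:1308.6377.

\bibitem[FH]{FH} A.~Floer and H.~Hofer,
Coherent orientations for periodic orbit problems in symplectic geometry,
{\it Math. Z.} {\bf 212} (1993), 13--38.

\bibitem[FHS]{FHS} A.~Floer, H.~Hofer, and D.A.~Salamon,
Transversality in elliptic Morse theory for the symplectic action,
{\it Duke Math. J.} {\bf 80} (1995), 251--292.

\bibitem[GS]{GS} A.R.~Gaio and D.A.~Salamon,
Gromov--Witten invariants of symplectic quotients and adiabatic limits,
preprint, June 2001; {\it J. Symplectic Geom.} {\bf 3} (2005), 55--159.

\bibitem[GV]{GV} I.~Gessel and G.~Viennot,
Binomial determinants, paths, and hook length formulae,
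{\it Adv. Math.} {\bf 58} (1985), 300--321.

\bibitem[HS]{HS} H.~Hofer and D.A.~Salamon,
Floer homology and Novikov rings, in {\it The Floer Memorial Volume},
Birkh\"auser, 1995, 483--524.

\bibitem[K]{Ki} F.~Kirwan,
{\it Cohomology of Quotients in Symplectic and Algebraic Geometry},
Princeton University Press, 1984.

\bibitem[MS]{MS} D.~McDuff and D.A.~Salamon,
{\it $J$-holomorphic Curves and Symplectic Topology}, second edition,
AMS Colloquium Publications {\bf 52}, 2012.

\bibitem[MP]{MP} D.R.~Morrison and M.R.~Plesser,
Summing the instantons: quantum cohomology and mirror symmetry in toric
varieties, {\it Nuclear Phys. B} {\bf 440} (1995), 279--354.

\bibitem[M]{Mu} I.~Mundet i Riera,
Hamiltonian Gromov--Witten invariants,
{\it Topology} {\bf 42} (2003), 525--553.

\bibitem[PSS]{PSS} S.~Piunikhin, D.A.~Salamon, and M.~Schwarz,
Symplectic Floer--Donaldson theory and quantum cohomology, in
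{\it Contact and Symplectic Geometry}, Cambridge University Press, 1996,
171--200.

\bibitem[PT]{PT} D.~Pomerleano and C.~Teleman,
Quantization commutes with reduction again: the quantum GIT conjecture I,
arXiv:2405.20301.

\bibitem[RT]{RT} Y.~Ruan and G.~Tian,
A mathematical theory of quantum cohomology,
{\it J. Differential Geom.} {\bf 42} (1995), 259--367.

\bibitem[TX]{TX} G.~Tian and G.~Xu,
Counting pointlike instantons virtually without gluing, arXiv:2110.15379.

\bibitem[W]{Wo} C.T.~Woodward,
Quantum Kirwan morphism and Gromov--Witten invariants of quotients I, II,
III, {\it Transform. Groups} {\bf 20} (2015), 507--556, 881--920,
1155--1193.

\bibitem[X1]{X1} G.~Xu,
Gauged Hamiltonian Floer homology I: definition of the Floer homology
groups, {\it Trans. Amer. Math. Soc.} {\bf 368} (2016), 2967--3015.

\bibitem[X2]{X2} G.~Xu,
Quantum Kirwan map and quantum Steenrod operation, arXiv:2405.12902.

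\bibitem[Zh]{Zh} Y.~Zhou,
Quasimap wall-crossing for GIT quotients, arXiv:1911.02745.

\bibitem[Zi]{Zi} F.~Ziltener,
A quantum Kirwan map: bubbling and Fredholm theory for symplectic vortices
over the plane, {\it Mem. Amer. Math. Soc.} {\bf 230} (2014).

\end{thebibliography}
\end{document}
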